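\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\a{\alpha}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\Oc{\mathcal{O}}
\def\Gc{\mathcal{G}}
\def\Zc{\mathcal{Z}}
\def\fa{\mathbf{a}}
\def\ff{\mathbf{f}}
\def\fs{\mathbf{s}}
\def\fo{\mathbf{0}}
\def\Bun{{\rm Bun}}
\def\Sel{{\rm Sel}}
\def\Aut{{\rm Aut}}
\def\ad{{\rm ad}\,}
\def\vol{{\rm vol}}
\def\disc{{\rm disc}}
\newcommand\pr[1]{\langle #1\rangle}

\title{On the $2$-torsion in class groups of quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

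\begin{document}
\maketitle

{\small I prove that the $2$-torsion subgroup of the class group has average order $O(X^\eps)$ over the
quartic fields of discriminant at most $X$. This is the averaged form of the $\ell$-torsion conjecture for
$\ell=2$ in degree four. The same bound holds for the second moment of the $2$-torsion over cubic fields.
The proof turns a torsion class into a bundle of type $E_6$ on the projective line with octahedral symmetry.
Hecke modifications then carry this bundle to one with a connected automorphism group,
and such bundles are counted by Tamagawa measures.}
\bigskip

\section{Introduction}

Let $K$ be a number field of degree $n$, and let $D_K$ be the absolute value of its discriminant.
For a prime $\ell$, denote by $h_\ell(K)$ the order of the $\ell$-torsion subgroup of the class group of $K$.
The {\em $\ell$-torsion conjecture} states that $h_\ell(K)\ll_{n,\ell,\eps}D_K^\eps$
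(see \cite{PTW} for its history and its relation to moments). Even on average over all fields of degree $n$,
very few cases are known. The classical ones are $(n,\ell)=(2,2)$, by genus theory,
$(2,3)$, due to Davenport and Heilbronn \cite{DH}, and $(3,2)$, due to Bhargava \cite{B2}.
The subject of this paper is the case $(4,2)$.

Here is what was known about the $2$-torsion in degrees three and four.

\begin{thm}{\em \cite{B2,BSTTTZ}}\label{t.known}
The number of quartic fields with $D_K\le X$ has order of magnitude $X$, and so does the sum of $h_2(F)$ over
the cubic fields with $D_F\le X$. Every cubic or quartic field satisfies $h_2(K)\ll D_K^{0.2785}$.
\end{thm}

This gives the bound $X^{1.2785}$ for the sum of $h_2$ over quartic fields and for the sum of $h_2^2$ over
cubic fields. I do not know of a better bound for either sum. The general estimates for torsion on average,
which begin with \cite{EPW}, have larger exponents in these cases. Bounded averages are known
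for thin families ordered by height, such as monogenized fields \cite{Siad,BSS}, and for the $3$-torsion in
$2$-extensions \cite{LWW}. The main result is as follows.

\begin{thm}\label{t.main}
For every $\eps>0$,
$$\sum_{[K:\Q]=4,\ D_K\le X}h_2(K)\ll_\eps X^{1+\eps}\qquad\mbox{and}\qquad
\sum_{[F:\Q]=3,\ D_F\le X}h_2(F)^2\ll_\eps X^{1+\eps}.$$
\end{thm}

No condition is imposed on the Galois group or on the ramification. By Theorem \ref{t.known}, the exponent $1$
is optimal in both sums. For each $a>0$, it follows that $h_2\le X^a$ for all but $O(X^{1-a+\eps})$ of the quartic
fields, and for all but $O(X^{1-2a+\eps})$ of the cubic fields, of discriminant at most $X$. In particular, the
bound of the $2$-torsion conjecture holds for $100\%$ of quartic fields. The Cohen--Lenstra--Martinet heuristics
predict more, namely asymptotic formulas for such sums over fields with Galois group $S_4$ or $S_3$.
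I do not prove these.

The proof goes as follows. A quartic field together with a $2$-torsion class gives, in essence, a torsor under the
group $\Ga=(\Z/2)^2\rtimes S_4$. This group lies in the split group $G$ of type $E_6$, where it is centralized by an
octahedral group $\La$ of automorphisms of $G$. Hence $\Ga$-torsors give rational points in the
open orbit of the stack of $\La$-equivariant $G$-bundles on $\P^1$. The anticanonical height of such a point turns
out to be at most a constant times the discriminant (Section \ref{s.oct}).

The covering $\P^1\to\P^1/\La$ has three branch points. A Hecke modification removes the orbifold structure at one
of them. With only two branch points left, all bundles have connected automorphism groups, and their integral
forms can be counted by volume. The difficulty is that the lattices attached to a field may be very skew.
Then no single modification need give a sharp count, and the modified bundles may be arbitrarily unstable.
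In Section \ref{s.proof}, I modify repeatedly, always along a shortest vector, and show that the count
is sharp at some stage of this process.

Several ingredients come from earlier work. The pair $(\La,\Ga)$ is an analogue of the commuting subgroups $A_5$ and
$S_6$ of $E_8$ found by Borovik \cite{Bo}, see also \cite{Lu}. Heights on stacks were related to discriminants in
\cite{ESZ}. Slopes of tangent lattices were brought into counting problems by Peyre \cite{Pe}.
The repeated modifications are a form of reduction theory for loop groups, which goes back to Garland \cite{Ga}.
At the ramified primes I use the parametrization of quartic algebras and rings by pairs of ternary quadratic forms
\cite{WY,B1}.

\section{Preliminaries}

This section sets up the counting tools. Subsection \ref{ss.metr} attaches lattices to points of quotient stacks.
Subsection \ref{ss.par} deals with parahoric bundles and with the number of their flags of given degrees.
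Subsection \ref{ss.vol} estimates the volume of an orbit with connected stabilizers.

\subsection{Metrized points}\label{ss.metr}

Let $U$ be a variety over $\Q$ with an action of $GL_N$, and let $\Omega$ be a compact subset of the adelic space
$U(\A)$. A {\em metrized point} of the stack $[U/GL_N]$ is a pair
$$(u,g)\in U(\Q)\times GL_N(\A)\quad\mbox{such that}\quad gu\in\Omega,$$
up to the equivalence $(u,g)\sim(ru,gr^{-1})$ for $r\in GL_N(\Q)$. Implied constants may depend on $U$, on $\Omega$
and on the vector bundles in question, but never on the point.

Let $E$ be an equivariant vector bundle on $U$. An integral model gives norms on $E$ over $\Omega$ at almost all
primes. At the other places, choose continuous families of lattice norms or Euclidean norms. For a metrized point
$(u,g)$, the norms $e\mapsto\|g_ve\|_v$ define a Euclidean lattice in $E_u$. Put
$\deg E=-\log({\rm covolume})$. Subspaces and quotients of $E_u$ carry the induced lattices.

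A morphism of bundles gives a {\em bounded} map of lattices, that is, a map with bounded denominator and bounded
real norm. So degrees are additive in exact sequences of bundles up to $O(1)$, and a bounded bijection does not
decrease the degree by more than $O(1)$. Suppose that $E$ has a filtration whose quotients are line bundles $L_i$, and
let $F\subset E_u$ be a subspace. The induced filtration of $F$ jumps at a set $I$ of $\dim F$ indices, and
$$\deg F\le\sum_{i\in I}\deg L_i+O(1).\eqno(1)$$

\medskip
{\bf Example.} Let $GL_1$ act on the affine line by squares, and take $\Omega=\widehat\Z\times\{\pm1\}$.
The metrized points with $u\ne0$ correspond to the nonzero integers $d$. The underlying rational point of
the stack is the algebra $\Q[x]/(x^2-d)$, and $\deg TU=\log|d|$.
\medskip

Metrized points can be transported in two ways. First, let $Z\to U$ be a proper equivariant map. The preimage of
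$\Omega$ is compact, so each rational point $z$ over $u$ gives a metrized point $(z,g)$.

Second, consider a morphism $[Z/GL_N]\to[U'/GL_{N'}]$. The pullback of $U'$ is a $GL_{N'}$-torsor $\widetilde Z\to Z$,
with an action of $GL_N\times GL_{N'}$. It is Zariski locally trivial, so the given compact subset of $Z(\A)$ is the
image of a compact set $\widetilde\Omega\subset\widetilde Z(\A)$. Given a metrized point $(z,g)$, lift $z$ to a
rational point $\tilde z$, and choose $g'$ such that $(g,g')\tilde z\in\widetilde\Omega$.
If $u'\in U'$ is the image of $\tilde z$, then $(u',g')$ is a metrized point of $[U'/GL_{N'}]$.
A bundle and its pullback have the same lattice, up to a bounded map with bounded inverse.

We will work with a large parameter $X$. A lattice is {\em moderate} if its successive minima lie between $X^{-A}$ and
$X^A$ for a fixed $A$.

\subsection{Parahoric bundles}\label{ss.par}

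Let $G$ be the split simply connected group of type $E_6$ over $\Q$, with a split maximal torus $T$.
Let $\fa$ be an alcove with a hyperspecial vertex $\fo$, which we take as the origin. Denote by $\a_0,\ldots,\a_6$
the simple affine roots, where $\a_1,\ldots,\a_6$ vanish at $\fo$. In a pairing $\pr{\a_j,\ga}$ only the linear
part of $\a_j$ is meant. Put $s_j\ga=\ga-\pr{\a_j,\ga}\a_j^\vee$, and fix a Weyl group invariant Euclidean norm on
$X_*(T)\otimes\R$.

A face $\ff$ of $\fa$ determines a parahoric group scheme over $\Q[[t]]$. Its reductive quotient $G_\ff$ has the simple
roots $\a_j$ with $j\in J(\ff)=\{j:\a_j|_\ff=0\}$. Denote by $2\rho_\ff$ the sum of its positive roots.

Let $\Gc$ be a parahoric Bruhat--Tits group scheme over $\P^1_\Q$ that is isomorphic to $G$ over the punctured formal
disc at a rational point $o$. Glue in the parahoric of $\ff$ at $o$ to get a group scheme $\Gc_\ff$, and denote by
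$\Bun_\ff$ the stack of $\Gc_\ff$-torsors. This stack is smooth, and its tangent complex at $x$ is
$R\Gamma(\P^1,\ad x)[1]$, see \cite{He}. Each quasi-compact open substack has the form $[U/GL_N]$, where $U$ is smooth and
quasi-projective. This follows from the case of vector bundles, since $\Bun_\ff$ is quasi-affine over a stack of vector
bundles \cite[Section 2]{AH}. We may take $U$ quasi-affine: pass to the $\Gm$-torsor of an ample linearized line
bundle, and induce from $GL_N\times\Gm$ to $GL_{N+1}$. Metrized points of $\Bun_\ff$ always refer to such a presentation.

The map $\Bun_\fa\to\Bun_\ff$ is smooth and projective, and its fibers are forms of the flag variety of $G_\ff$.
When $J(\ff)=\{j\}$, we write $\Bun_j$ for $\Bun_\ff$. Each representation of $G_\ff$ gives a vector bundle on
$\Bun_\ff$. In particular, each character $\chi$ of $T$ gives a line bundle $L_\chi$ on $\Bun_\fa$.
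For a metrized point $y$ of $\Bun_\fa$, define its {\em degree vector} $\ga(y)\in X_*(T)\otimes\R$ by
$$\pr{\chi,\ga(y)}=-\deg L_\chi+O(1).$$
Then the relative tangent line of $\Bun_\fa\to\Bun_j$ has degree $\pr{\a_j,\ga(y)}+O(1)$ at $y$.

\begin{lemma}\label{l.line}
Fix a metrized point of $\Bun_j$, and consider its rational lifts $y$ to $\Bun_\fa$. Put $d(y)=\pr{\a_j,\ga(y)}$.

1) There is a lift with $d(y)\le O(1)$. The number of lifts with $d(y)\le b$ is $O(1+e^b)$.

2) Two distinct lifts satisfy $d(y)+d(y')\ge-O(1)$ and $\ga(y')-\ga(y)\in\R\a_j^\vee+O(1)$.
\end{lemma}

\begin{proof}
There is a weight $\chi$ with $\pr{\chi,\a_j^\vee}=1$, so $\Bun_\fa$ is the projectivization of a rank two bundle on
$\Bun_j$. The lifts are thus the primitive vectors $\pm v$ of a plane lattice, and
$d(y)=\log(|v|^2/{\rm covolume})+O(1)$. The statements on $d$ are now elementary facts on plane lattices.
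If $\pr{\chi,\a_j^\vee}=0$, then $L_\chi$ is a pullback from $\Bun_j$. This gives the last statement.
\end{proof}

\begin{lemma}\label{l.flag}
Fix a metrized point of $\Bun_\ff$ that has a rational lift to $\Bun_\fa$. Then it has a lift $y$ such that
$\pr{\a_j,\ga(y)}\le O(1)$ for all $j\in J(\ff)$. For $b\ge0$, the number of lifts such that
$\pr{\a_j,\ga(y)}\le b$ for all $j\in J(\ff)$ is $O(e^{C_0b})$, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $E$ be the bundle given by the representation of $G_\ff$ with the highest weight $2\rho_\ff$. A lift is determined
by the line $L_{2\rho_\ff}\subset E$. Take a lift for which this line has the largest degree. If
$\pr{\a_j,\ga(y)}$ were large for some $j\in J(\ff)$, then Lemma \ref{l.line} would give a lift with a larger degree.
This proves the first statement.

A lift gives a filtration of $E$ with the quotients $L_{2\rho_\ff-\beta}$, where each $\beta$ is a sum of simple roots
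of $G_\ff$. Under the condition of the second statement, (1) shows that every line in $E$ has degree at most
$\deg L_{2\rho_\ff}+Cb+O(1)$, with $C$ absolute. So $L_{2\rho_\ff}$ is spanned by a lattice vector whose length is
$O(e^{Cb})$ times the first minimum. There are $O(e^{Cb\,{\rm rk}E})$ such vectors.
\end{proof}

\subsection{Volumes of orbits}\label{ss.vol}

The following estimate uses Weil's method of summing Tamagawa numbers over rational orbits (compare \cite{BR}).
Fix a Haar measure on $GL_N(\A)$.

\begin{prop}\label{p.vol}
Let $U$ be smooth and quasi-affine, and let $\Oc\subset U$ be a geometric orbit defined over $\Q$ whose
stabilizers $H_u$ are connected. For $u\in\Oc(\Q)$, denote by $A_u$ the set of $g\in GL_N(\A)$ such that
$gu\in\Omega$, the lattice of the standard representation is moderate, and $\deg T_u\Oc\le\tau$. Then
$$\sum_{u\in GL_N(\Q)\backslash\Oc(\Q)}\vol\bigl(A_u/H_u(\Q)\bigr)\ll e^\tau(\log X)^{O(1)}.$$
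Here $T_u\Oc$ carries the lattice induced from $T_uU$.
\end{prop}

\begin{proof}
Embed $U$ equivariantly in a representation $\Q^m$ as a locally closed subvariety. Choose integral models outside
a large finite set $S$ of places, and put $d=\dim\Oc$.

We first bound the range of integration. If $g\in A_u$, then by reduction theory $(u,g)$ is equivalent to a pair in
which $g_p\in GL_N(\Z_p)$ for all $p$, and the entries of $g_\infty^{\pm1}$ are $X^{O(1)}$. For this pair, the
coordinates of $u$ have bounded denominators and size $X^{O(1)}$. This has two consequences.

(a) If $p\notin S$ and $g_pu\notin\Oc(\Z_p)$, then $p\le X^{O(1)}$. Indeed, $p$ divides the values at $u$ of a fixed
set of equations for the boundary $\overline\Oc\setminus\Oc$, and one of these values is not zero.

(b) The rational characters of $H_u$ correspond to the equivariant line bundles on $\Oc$. Choose a basis
$\chi_1,\ldots,\chi_r$. Since $\Oc$ is quasi-affine, the line bundle of $\chi_i$ is a subbundle of the bundle given by a
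representation of $GL_N$. Denote by $b_i(g)$ the degree of its fiber at $u$ in the lattice of that representation.
Then $b_i(gh)=b_i(g)-\log|\chi_i(h)|$ for $h\in H_u(\A)$. This fiber is an algebraic function of $u$, so
$b_i=O(\log X)$ on $A_u$.

Next, let $\nu_v$ be the measure on $\Oc(\Q_v)$ defined by the norm on $TU$. Over $\Omega$, it is at most a constant
times $\sum_I|dx_I|_v$, where $x_I$ runs over the coordinate projections to $d$-dimensional space. The constant is $1$
for $v\notin S$. The fibers of these projections on $\Oc$ have boundedly many isolated points. Hence the part of
$\Oc(\Q_v)$ that lies in the projection of $\Omega$ has finite measure. For $p\notin S$, it also follows that the part
in one residue class modulo $p$ has measure $O(p^{-d})$. The boundary has $O(p^{d-1})$ points over $\F_p$, so
$$\nu_p\bigl((\Oc(\Q_p)\cap U(\Z_p))\setminus\Oc(\Z_p)\bigr)=O(1/p).$$
By Lang's theorem, $|\Oc(\F_p)|$ is the quotient of $|GL_N(\F_p)|$ by the number of points of a stabilizer.
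Multiply $\nu_p$ by the quotient of the usual convergence factors for $GL_N$ and for $H_u$, which do not depend on $u$.
Then $\nu_p(\Oc(\Z_p))=1+O(p^{-2})$, and $\nu=\prod\nu_v$ is a measure on $\Oc(\A)$. The set $\Omega_X$ of all
points of $\Oc(\A)\cap\Omega$ that satisfy (a) has measure
$$\nu(\Omega_X)\ll\prod_{p\le X^{O(1)}}\bigl(1+O(1/p)\bigr)\ll(\log X)^{O(1)}.$$

Now disintegrate the Tamagawa measure of $GL_N(\A)$ along the map $g\mapsto gu$. Take a rational basis of the Lie
algebra of $H_u$ and complete it to a basis of $\mathfrak{gl}_N$. Translate the added vectors to $g$. Their images at $gu$
span a parallelepiped, and the product of its volumes over all places is $e^{-\deg T_u\Oc}$. So the measure on a
fiber $gH_u(\A)$ is, up to a constant, $e^{\deg T_u\Oc}$ times the left Tamagawa measure of $H_u$. By (a) and (b),
$$\vol\bigl(A_u/H_u(\Q)\bigr)\ll e^\tau(\log X)^r\,{\rm Tam}(H_u)\,\nu\bigl(\Omega_X\cap GL_N(\A)u\bigr),$$
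where ${\rm Tam}$ denotes the Tamagawa number.

The number of rational orbits in $GL_N(\A)u$ is $|\ker^1(\Q,H_u)|$, where $\ker^1$ is the set of locally trivial classes
in $H^1$. By Sansuc's formula \cite[Theorem 10.1]{Sa} and by \cite{Ko,Ch},
$${\rm Tam}(H_u)\,|\ker^1(\Q,H_u)|=|{\rm Pic}\,H_u|.$$
(None of the three terms changes when we divide by the unipotent radical.) The right hand side is at most
$|{\rm Pic}\,H_{u,\Qb}|\cdot|H^1(\Q,X^*(H_{u,\Qb}))|$, which does not depend on $u$. It remains to sum over the adelic orbits.
\end{proof}

\section{Octahedral bundles}\label{s.oct}

In this section, I construct the group scheme $\Gc$ to which Subsection \ref{ss.par} will be applied, and attach
metrized points to torsion classes.

Let $V=\Q^3$, with the basis $v_1,v_2,v_3$. The middle node of the Dynkin diagram defines the $\Z/3$-grading
$$\g={\rm Lie}\,G=\mathfrak{sl}(V)^{\oplus3}\oplus V^{\otimes3}\oplus(V^*)^{\otimes3}.$$
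It gives a homomorphism $SL(V)^3\to G$ with central kernel, and a subgroup $\mu_3\subset\Aut(G)$ that acts on
$V^{\otimes3}$ by scalars. Make these identifications by means of a Chevalley basis. Then the Chevalley involution
$\theta$ acts on each $SL(V)$ as the inverse transpose. It is an outer automorphism of $G$.

Let $M\simeq(\Z/2)^2$ be the group of diagonal matrices in $SO(V)$. Embed $S_3$ in $SO(V)$ by multiplying each
permutation matrix by its sign. Then $M\rtimes S_3=S_4$. Denote the projection to $S_3$ by $g\mapsto\bar g$. Put
$$\Ga=\{(m_1s,m_2s,m_3s):\ m_i\in M,\ m_1m_2m_3=1,\ s\in S_3\}\subset G.$$
We identify $S_4$ with the subgroup $\{(g,g,\bar g)\}$, and $M$ with the normal subgroup $\{(1,m,m)\}$. Thus
$\Ga=M\rtimes S_4$.

\begin{lemma}\label{l.oct}
There is a finite $\Q$-subgroup $\La\subset\Aut(G)$ containing $\mu_3$ and $\theta$ such that $\La(\Qb)\simeq S_4$,
and such that the group $G^\La$ is finite and contains $\Ga$.
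\end{lemma}

\begin{proof}
The weights $\beta_i$ of the vectors $v_i^{\otimes3}$ are three roots with zero sum. So the roots $\pm\beta_i$ define a
subgroup $SL_3\subset G$. The element $a=\sum v_i^{\otimes3}$ of its Lie algebra is a cyclic matrix, and hence is regular
semisimple. By cyclic symmetry, $[a,\theta a]$ is a multiple of $\sum\beta_i^\vee=0$. So $a$ and $\theta a$ span the Lie
algebra of a maximal torus $T'\subset SL_3$, which is normalized by $\mu_3$ and $\theta$.

A generator of $\mu_3$ has no fixed vectors in this Lie algebra, so it permutes the three involutions of $T'$
cyclically. It is inverted by $\theta$. Hence $T'[2]$, $\mu_3$ and $\theta$ generate a form $\La$ of $S_4$.
The group $\Ga$ is fixed by $\mu_3$ and $\theta$. It multiplies both $a$ and $\theta a$ by the sign of $s$,
so it also centralizes $T'[2]$.

An involution of $T'$ is conjugate to $\beta_1^\vee(-1)$, so its trace on $\g$ is $38-40=-2$. A generator of $\mu_3$ has
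trace $24-27=-3$. Thus the invariants of the alternating subgroup of $\La$ in $\g$ have dimension
$(78-3\cdot2-8\cdot3)/12=4$. They contain the common kernel of the $\beta_i$ in the diagonal Cartan subalgebra,
and so coincide with it. On this kernel $\theta=-1$. Hence $\g^\La=0$.
\end{proof}

As a representation of $S_3$, the space $V$ is the sum of the sign representation and a plane $W$. Let
$\mu:\Gm\to G$ be the cocharacter of the third factor $SL(V)$ with the weight $1$ on $W$ and the weight $-2$ on the
sign representation. It defines a grading $\g=\bigoplus_{|k|\le3}\g(k)$ with
$$\g(0)=\mathfrak{sl}(V)\oplus\mathfrak{sl}(V)\oplus\mathfrak{gl}(W),\qquad \g(1)=V\otimes V\otimes W.$$
Up to conjugacy, $\mu$ is the fundamental coweight of the middle node, so $\g(1)$ and $\g(-1)$ generate $\g$.
The subgroup $\mu_3\subset\La$ acts through $\mu$.

Denote by $R\subset G$ the image of $SL(V)\times GL(W)$, where $SL(V)$ is embedded diagonally in the first two factors.
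This group of dimension $12$ contains $S_4$ and the image of $\mu$. It acts on the space
$$Y={\rm Sym}^2V\otimes W\subset\g(1)$$
of pairs of ternary quadratic forms.

\begin{lemma}\label{l.triple}
There are a homomorphism $\phi:PGL_2\to G$ centralizing $S_4$, an embedding $\iota:\La\to PGL_2$, and an involution
$\sigma\in\Aut(G)$, all defined over $\Q$, with the following properties.

1) The map $\phi$ restricts to $\mu$ on the diagonal torus. It takes the standard nilpotent element to
$e=\sum_{i\in\Z/3}v_i\otimes v_i\otimes(v_{i+1}-v_{i+2})\in Y$.

2) The involution $\sigma$ fixes $R$ and the image of $\phi$. On $\g(1)$, it exchanges the two factors $V$.

3) Each $\la\in\La$ equals ${\rm Ad}\,\phi(\iota\la)\circ\sigma_\la$, where $\sigma_\la=1$ for even $\la$ and
$\sigma_\la=\sigma$ for odd $\la$.

4) The stabilizer of $e$ in $R$ is $S_4$.
\end{lemma}

\begin{proof}
Each of the three pieces of the $\Z/3$-grading has a one-dimensional space of $S_4$-invariants. These are spanned by
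$h=2\,d\mu(1)$, by $e$ and by $\theta e$. We have $[h,e]=2e$, and the Killing form does not vanish on $(e,\theta e)$.
So $\g^{S_4}\simeq\mathfrak{sl}_2$, which defines $\phi$.

The group $\La$ preserves $\g^{S_4}$. This action defines $\iota$. Then
$\la\mapsto\sigma_\la={\rm Ad}\,\phi(\iota\la)^{-1}\circ\la$ is a homomorphism to the centralizer of
$\phi(PGL_2)S_4$ in $\Aut(\g)$.

An element $z$ of this centralizer is determined by its action on $\g(1)$. This action normalizes that of
$\g(0)$. So it has the form $A_1\otimes A_2\otimes A_3$, possibly followed by the exchange of the factors $V$. The exchange
commutes with $S_4$ and fixes $e$, hence so does $A_1\otimes A_2\otimes A_3$. For $i=1,2$, we get
$A_igA_i^{-1}=\chi_i(g)g$, where $\chi_i$ is a character of $S_4$. Determinants give $\chi_i^3=1$, so $\chi_i=1$.
By Schur's lemma, $A_1$, $A_2$ and then $A_3$ are scalars. Since $ze=e$, the element $z$ acts on $\g(1)$ as the identity or
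as the exchange.

As $\theta$ is outer, $\sigma=\sigma_\theta$ is not the identity. This proves 2) and 3). The kernel of $\iota$ is a
normal subgroup of $\La$ of order at most two, so it is trivial.

The pencil of conics $e$ has the four base points $(\pm1:\pm1:1)$, on which $S_4$ induces all permutations.
An element of $R$ that fixes $e$ and each of these points is a scalar on $V$, and so acts trivially on $\g(1)$.
Then it is central in $G$. It is also fixed by $\sigma$, which inverts the center $\mu_3$ of $G$. This proves 4).
\end{proof}

Let $\La$ act on $C=\P^1$ through $\iota$. Put $\Gc=({\rm Res}_{C/(C/\La)}G)^\La$. This is a parahoric Bruhat--Tits
group scheme over $C/\La\simeq\P^1$. Its torsors are the $\La$-equivariant $G$-torsors on $C$ of the same local
type as the trivial one, and the local type is constant in connected families \cite{BS,Da}.

Let $o\in C/\La$ be the image of a fixed point of $\mu_3$, and let $z$ be a coordinate at this fixed point on which
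$\mu_3$ acts by a character. Put $t=z^3$. Conjugation by $\mu(z)^{\pm1}$ identifies $\Gc$ over $\Q((t))$ with the split
group $G$. It identifies $\Gc$ over $\Q[[t]]$ with the parahoric of a vertex $\fs$, and $G_\fs$ is the image of $SL(V)^3$.
Choose an alcove $\fa$ with the vertex $\fs$. We are now in the setting of Subsection \ref{ss.par}, and $\Bun_\fs$ is
the stack of $\Gc$-torsors.

The trivial torsor has $H^1(\ad)=0$ and the finite automorphism group $G^\La$. Let $[U/GL_N]$ be a connected
quasi-compact open substack of $\Bun_\fs$ that contains it. The determinant $\Delta$ of the map
$\mathfrak{gl}_N\to TU$ is an invariant section of $\det TU$. It is the canonical section of
$\det R\Gamma(\ad)^{-1}$, and $\{\Delta\ne0\}$ is the orbit of the trivial torsor.

\begin{lemma}\label{l.family}
There is a morphism $[Y/R]\to\Bun_\fs$ that takes $e$ to the trivial torsor and induces the inclusion
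$S_4\subset G^\La$ on the stabilizers. The pullback of $\Delta$ is a nonzero constant times the discriminant of
a pair of ternary quadratic forms.
\end{lemma}

\begin{proof}
Let $B\subset PGL_2$ be the upper triangular subgroup, so that $C=PGL_2/B$. For $b\in Y$, let $B\to G$ be the
homomorphism that is $\mu$ on the diagonal torus and takes the standard nilpotent element to $b$. Put
$E_b=PGL_2\times^BG$. The formula
$$\la[p,g]=[\iota(\la)p,\ \sigma_\la(g)\phi(\iota\la)^{-1}]$$
makes $E_b$ a $\La$-equivariant $G$-torsor. An element $r\in R$ gives the isomorphism $[p,g]\mapsto[p,rg]$ from $E_b$ to
$E_{rb}$. The map $[p,g]\mapsto(pB,\phi(p)g)$ is an equivariant trivialization of $E_e$. This proves the first statement.

The bundle $\ad E_b$ has a filtration with the quotients $\Oc_C(-2k)\otimes\g(k)$, which do not depend on $b$.
Let $C^i$ be the space of $\La$-invariants in $H^i$ of their sum. For $k=1,2,3$, the space $H^1(\Oc_C(-2k))$ is the
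irreducible representation of $PGL_2$ of dimension $1$, $3$, $5$. The last two contain no one-dimensional
representation of the octahedral group. Hence $C^1=\g(1)^\sigma=Y$. Since $R\Gamma(\ad E_e)^\La=0$, the space
$C^0$ also has dimension $12$. It contains ${\rm Lie}\,R\subset\g(0)^\sigma$, and so is equal to it.

Thus $\Delta$ pulls back to an $R$-equivariant polynomial map from $Y$ to $\det C^1\otimes(\det C^0)^{-1}$. The cocharacter
$\mu$ has the weight $1$ on $Y$ and the weight $12$ on this line. So the polynomial is homogeneous of degree $12$.
It has no zeros on the orbit of $e$, which is the complement of the discriminant hypersurface \cite{WY}.
The discriminant is irreducible of degree $12$, and the second statement follows.
\end{proof}

For the hyperspecial vertex, the stack has a much simpler structure.

\begin{lemma}\label{l.two}
A quasi-compact open substack of $\Bun_\fo$ has finitely many isomorphism classes of $\Qb$-points. The automorphism
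group of each of them is connected.
\end{lemma}

\begin{proof}
Work over $\Qb$. The group scheme $\Gc_\fo$ is reductive outside the two branch points of $C\to C/\La$ of orders $2$ and $4$.
Let $C'\simeq\P^1$ be the cyclic covering of degree $4$ branched at these two points. Near each of them, $C'$ factors
through $C$ \'etale locally. So $\Gc_\fo$ is the group of invariants of a simply connected semisimple group scheme $G'$
on $C'$ with an action of $\Z/4$. The $\Gc_\fo$-torsors form a full subcategory of the equivariant $G'$-torsors.
Since $C'$ is simply connected, $G'$ is an inner form of $G$.

By Grothendieck's theorem \cite{Gr}, a bounded family of $G'$-torsors has finitely many isomorphism classes. Moreover,
evaluation at a point maps the automorphism group $A$ of such a torsor onto a parabolic subgroup $P$ of $G$, with
unipotent kernel. The equivariant structures on a torsor, if there are any, are classified by $H^1(\Z/4,A)$.
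This set is finite, which proves the first statement.

Fix an equivariant structure, and evaluate at a fixed point of $\Z/4$. The map $A^{\Z/4}\to P^{\Z/4}$ is surjective
with connected kernel, as the characteristic is zero. The parabolic $P$ is defined by an invariant cocharacter.
So $P^{\Z/4}$ is a parabolic subgroup of $G^{\Z/4}$. The latter group is connected by Steinberg's theorem
\cite[Theorem 8.1]{St}. Hence $P^{\Z/4}$ and $A^{\Z/4}$ are connected.
\end{proof}

We now pass to number fields. A quartic \'etale algebra $K$ over $\Q$ is given by a homomorphism from the Galois group
to $S_4$. This makes $M$ into a Galois module $M_K$. Denote by $\Sel(K)\subset H^1(\Q,M_K)$ the group of
classes that are trivial at the primes dividing $2D_K$ and unramified at the other primes.

A class $\xi\in\Sel(K)$ gives a torsor under $\Ga=M\rtimes S_4$. Twist the trivial $\Gc$-torsor by it, and denote the
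result by $x(K,\xi)\in\Bun_\fs(\Q)$. Since $G^\La$ is finite, each isomorphism class arises from a bounded number of
pairs $(K,\xi)$.

\begin{prop}\label{p.points}
There are $U$ and $\Omega$ such that every $x(K,\xi)$ with $D_K\le X$ underlies a metrized point with the following
properties.

1) $\deg TU\le\log X+O(1)$.

2) The lattice of any fixed vector bundle on $[U/GL_N]$ is moderate.

3) The point has a rational lift to $\Bun_\fa$.
\end{prop}

\begin{proof}
Choose $U$ so that $[U/GL_N]$ contains the image of $[Y/R]$. Spread out the morphisms from $[Y/R]$ and from
$B\Ga$ outside a finite set $S$ of places that contains $2$ and $\infty$. By Hilbert's Theorem 90, the point $x(K,\xi)$ is
represented by some $u\in U(\Q)$. We find a suitable point $g_vu$ in its orbit at each place $v$.

For $v\in S$, there are only finitely many $\Ga$-torsors over $\Q_v$. Choose one point of $U(\Q_v)$ for each, and let
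$\Omega_v$ be the set of these points. For $p\notin S$, put $\Omega_p=U(\Z_p)$. If $p\nmid D_K$, then the torsor is
unramified, and it gives a point of $U(\Z_p)$ with $\|\Delta\|_p=1$. For almost all $p$, we may take $u$ itself.

If $p\mid D_K$, then the torsor over $\Q_p$ is induced from the $S_4$-torsor of $K$. By \cite{B1}, the maximal order of $K$
comes from an integral pair $b\in Y$ such that $|\disc\,b|=D_K$ and the scheme of base points of $b$ is ${\rm Spec}\,K$. By
Lemma \ref{l.triple}, the $S_4$-torsor $\{r\in R:re=b\}$ is the torsor of $K$. So Lemma \ref{l.family} gives a point
of $U(\Z_p)$ in the orbit of $u$ with $\|\Delta\|_p=|D_K|_p$. Since $\deg TU=-\sum_v\log\|\Delta\|_v$, statement 1) follows.

A vector bundle $E$ restricts to a representation of the finite group $G^\La$ on the open orbit. Choose finitely many
homogeneous invariants of this representation with no common zero except the origin. After multiplication by a power
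$\Delta^A$, each of them extends to an invariant section of some ${\rm Sym}^mE^*\otimes(\det TU)^{\otimes A}$ on $U$.
Evaluate these sections on a nonzero vector of $E_u$, and apply the product formula. We get that each line in $E_u$ has
degree at most $O(\log X)$. The same holds for $E^*$, which proves 2).

Finally, the $G_\fs$-torsor of $x(K,\xi)$ at $o$ is induced through $\Ga\subset SL(V)^3$. So it is trivial, and 3) holds.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

We will prove that
$$\sum_{D_K\le X}|\Sel(K)|\ll_\eps X^{1+\eps},\eqno(2)$$
where the sum is over all quartic \'etale algebras.

Let us first check that (2) implies the theorem. The comparison of torsion groups used here is standard (see e.g.
\cite{Ts}). Let $\Sigma$ be the set of primes dividing $2D_K$, and let $G_\Sigma$ be the Galois group of the maximal
extension of $\Q$ unramified outside $\Sigma$ and $\infty$. The index of $\Sel(K)$ in $H^1(G_\Sigma,M_K)$ and the order of
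$H^1(G_\Sigma,\F_2)$ are at most $O(1)^{|\Sigma|}\ll D_K^\eps$. The permutation module $\F_2^4$ has a filtration with the
quotients $\F_2$, $M_K$, $\F_2$. So for a quartic field, class field theory and Shapiro's lemma give
$$h_2(K)\le|H^1(G_\Sigma,\F_2^4)|\ll D_K^\eps|\Sel(K)|.$$
This yields the first estimate. In the same way, $h_2(F)\ll D_F^\eps|\Sel(\Q\times F)|$ for a cubic field $F$.
Each $\xi\in\Sel(\Q\times F)$ gives a homomorphism to $M\rtimes S_3=S_4$, and so a quartic algebra $K_\xi$ with the cubic
resolvent $F$. The local conditions imply that $D_{K_\xi}=D_F$ and $\Sel(K_\xi)=\Sel(\Q\times F)$. An algebra arises from at
most six pairs $(F,\xi)$. Hence $\sum_F|\Sel(\Q\times F)|^2\le6\sum_K|\Sel(K)|$, which yields the second estimate.

Suppose that (2) is false. Then there is $s>1$ such that, for a sequence of $X$ tending to infinity,
Proposition \ref{p.points} gives at least $X^s$ metrized points whose underlying rational points are pairwise
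non-isomorphic. From now on, $X$ runs through a subsequence of this sequence.

For a word $(j_1,\ldots,j_k)$ in the letters $0,\ldots,6$, consider the stack of {\em galleries}
$$\Zc=\Bun_\fa\times_{\Bun_{j_1}}\Bun_\fa\times_{\Bun_{j_2}}\cdots\times_{\Bun_{j_k}}\Bun_\fa.$$
Its points are sequences $(y_0,\ldots,y_k)$. Let $\pi:\Zc\to\Bun_\fs$ be given by $y_0$. For a face $\ff$, let
$\pi':\Zc\to\Bun_\ff$ be given by $y_k$. Both maps are smooth and projective. Each of them is a tower of $k$
projective line bundles over a flag bundle.

A {\em family} consists of a word and, for each $X$, a set of at least $X^{s-o(1)}$ rational galleries lying
over distinct metrized points from our collection. We require that the vectors $\ga(y_i)/\log X$ tend uniformly to
limits $\ga_i$, and that
$$\pr{\a_j,\ga_0}\le0\ \ (j\in J(\fs)),\qquad
d_i:=\pr{\a_{j_i},\ga_{i-1}}>0,\qquad\pr{\a_{j_i},\ga_i}\le0\ \ (1\le i\le k).$$
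Call $\ga_k$ the {\em last vector} of the family. A truncation of a family is a family. If the galleries of a family
are divided into $X^{o(1)}$ classes for each $X$, then the largest classes again form a family.

\begin{lemma}\label{l.extend}
1) There is a family with $k=0$.

2) Let a family have the last vector $\ga$, and let $d=\pr{\a_j,\ga}>0$. Then there is a family whose word is obtained by
appending $j$, and whose galleries extend some of the given ones. Its last vector is $\ga-c\a_j^\vee$,
where $d/2\le c\le d$.

3) On a family, the lattice of any fixed vector bundle on $\pi^{-1}[U/GL_N]$ is moderate.
\end{lemma}

\begin{proof}
For each of our metrized points, choose a lift $y_0$ as in the first statement of Lemma \ref{l.flag}.
The line $L_{2\rho_\fs}$ lies in a moderate lattice, so $\pr{2\rho_\fs,\ga(y_0)}\ge-O(\log X)$. The roots $\a_j$ with
$j\in J(\fs)$ form a basis, hence $\ga(y_0)=O(\log X)$. Divide the points into classes according to the integer parts
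of the coordinates of $\ga(y_0)$. Keep the largest class, and pass to a subsequence of $X$. This proves 1).

For 2), let $y_{k+1}$ be a lift with $\pr{\a_j,\ga(y_{k+1})}\le O(1)$ of the image of $y_k$ in $\Bun_j$. It differs from
$y_k$ for large $X$. Apply the second part of Lemma \ref{l.line}, and divide into classes as before.

For 3), choose a $\pi$-ample line bundle $L$ that is a product of bundles $L_\chi$ pulled back from the factors of $\Zc$.
Then $\deg L=O(\log X)$. Any vector bundle $E$ is a subbundle of $\pi^*E'\otimes L^{\otimes m}$ for some vector
bundle $E'$ and some $m$. By Proposition \ref{p.points}, all lines in $E$ have degree at most $O(\log X)$.
The same applies to $E^*$.
\end{proof}

Fix a face $\ff$. For a gallery with the image $x'\in\Bun_\ff$, the differential of $\pi'$ gives the Kodaira--Spencer map
$$\kappa:T_\pi\to H^1(\P^1,\ad x'),$$
where $T_\pi$ is the relative tangent space. The bundle $T_\pi$ has a filtration by line bundles. On a family,
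their degrees divided by $\log X$ tend to the numbers $\pr{\a_{j_i},\ga_i}$ and $\pr{\beta,\ga_0}$, where $\beta$ runs over the
positive roots of $G_\fs$. None of these numbers is positive. So by (1), the assumption on $\ker\kappa$ in the next lemma
always holds with $q=0$.

\begin{lemma}\label{l.count}
Suppose that the images in $\Bun_\ff$ of the galleries of a family fall into finitely many isomorphism classes over
$\Qb$, and have connected automorphism groups. Let $q,\delta\ge0$ be such that
$$\deg\ker\kappa\le(-q+o(1))\log X\qquad\mbox{and}\qquad\pr{\a_j,\ga_k}\le\delta\quad(j\in J(\ff)).$$
Then
$$s\le1-q-\pr{2\rho_\ff,\ga_k}+C_0\delta.$$
\end{lemma}

\begin{proof}
Choose an open substack $[U'/GL_{N'}]\subset\Bun_\ff$ that contains the image of $\pi^{-1}[U/GL_N]$. Transport the
galleries to metrized points $(u,g)$ of it. We may assume that all points $u$ lie in one geometric orbit $\Oc$.
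The space $H^1(\ad x')$ is the normal space $T_uU'/T_u\Oc$, and we give it the quotient lattice.

Consider the variety $\widetilde Z$ of Subsection \ref{ss.metr}, which maps smoothly to both $U$ and $U'$.
The lattices of $\mathfrak{gl}_N$ and $\mathfrak{gl}_{N'}$ have degree $O(1)$. Computing $\deg T\widetilde Z$ in two ways,
we get
$$\deg TU+\deg T_\pi=\deg TU'+\deg T_{\pi'}+O(1).$$
The map $\kappa$ is induced by the morphism of bundles $T_{\widetilde Z/U}\to TU'$, so it is bounded. It is also surjective.
Indeed, our point of $U$ lies in an open orbit, so $T\widetilde Z=T_{\widetilde Z/U}+\mathfrak{gl}_N$ there, and
$\mathfrak{gl}_N$ maps to zero in $TU'$. Therefore
$$\deg TU'-\deg T_u\Oc\ge\deg T_\pi-\deg\ker\kappa-O(1).$$
Together, the last two formulas give
$$\deg T_u\Oc+\deg T_{\pi'}\le\deg TU+\deg\ker\kappa+O(1).\eqno(3)$$
The tower structure of $\pi'$ shows that $\deg T_{\pi'}/\log X$ tends to $\sum d_i+\pr{2\rho_\ff,\ga_k}$. So by
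Proposition \ref{p.points}, we have $\deg T_u\Oc\le\tau$, where
$$\tau=\Bigl(1-q-\sum d_i-\pr{2\rho_\ff,\ga_k}+o(1)\Bigr)\log X.$$

Now take any metrized point $(u,g)$ of $[U'/GL_{N'}]$. Count the rational galleries over it such that
$$\pr{\a_j,\ga(y_k)}\le(\delta+o(1))\log X\ \ (j\in J(\ff)),\qquad
\pr{\a_{j_i},\ga(y_{i-1})}\le(d_i+o(1))\log X.$$
Choose $y_k$ by Lemma \ref{l.flag}, and then $y_{k-1},\ldots,y_0$ by Lemma \ref{l.line}. The number of such galleries
is at most
$$Q=X^{C_0\delta+\sum d_i+o(1)}.$$

Let $u$ run over representatives of $GL_{N'}(\Q)\backslash\Oc(\Q)$. Each member of our family is given by a triple $(u,g,z)$,
where $z$ is a rational gallery over $u$. Distinct members with the same $u$ give distinct $H_u(\Q)$-orbits of $z$,
and the stabilizer of $z$ has order at most $|G^\La|$. Fix a compact neighborhood $\mathcal K$ of the identity in
$GL_{N'}(\A)$. If we replace $g$ by an element of $\mathcal Kg$, then all degrees change by $O(1)$. So after enlarging the compact
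set and the constants, we have $\mathcal Kg\subset A_u$ in the notation of Proposition \ref{p.vol}. Here we use the third
part of Lemma \ref{l.extend}.

Integrate the number of galleries counted above over $A_u/H_u(\Q)$, and sum over $u$. Each member of the family
contributes at least $\vol(\mathcal K)/|G^\La|$. Hence
$$X^{s-o(1)}\ll Q\sum_u\vol\bigl(A_u/H_u(\Q)\bigr)\ll Qe^\tau(\log X)^{O(1)}.$$
The terms $\sum d_i$ cancel, and the lemma follows.
\end{proof}

It remains to find a family for which this bound is close to $1$. Let $m$ be the infimum of the norms of the last vectors
of all families. Call a vector {\em minimal} if it has norm $m$ and lies in the closure of the set of last vectors.
Minimal vectors exist by compactness.

Let $\ga$ be minimal, and let $\pr{\a_j,\ga}>0$. Take families whose last vectors tend to $\ga$, and extend them by
Lemma \ref{l.extend}. The new last vectors have norm at least $m$. But for $d=\pr{\a_j,\ga}$ and $d/2\le c<d$, the
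vector $\ga-c\a_j^\vee$ is shorter than $\ga$. So the new last vectors tend to $s_j\ga$, which is again minimal.
After finitely many such reflections with $j\ne0$, we get a minimal vector $\ga$ with
$$\pr{\a_j,\ga}\le0\qquad(j=1,\ldots,6).$$
If $\ga=0$, apply Lemmas \ref{l.two} and \ref{l.count} with $\ff=\fo$ and $q=0$ to families whose last vectors tend to zero.
This gives $s\le1$, a contradiction.

Assume that $\ga\ne0$. Choose a dominant element $\nu$ of the coroot lattice that is orthogonal to the same roots as
$\ga$. The translation by $\nu$ has length $D=\pr{2\rho_\fo,\nu}$ in the affine Weyl group. Take a reduced word
$w=(i_1,\ldots,i_D)$ for it. The corresponding gallery of alcoves goes from $\fa$ to $\fa+\nu$. The wall crossed at its $l$-th step
is given by an affine root that is positive on $\fa$ and negative on $\fa+\nu$. Its linear part
$s_{i_1}\cdots s_{i_{l-1}}\a_{i_l}$ is negative on $\nu$, and hence positive on $\ga$. So there is $\eta>0$ such that
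$$\pr{\a_{i_l},\,s_{i_{l-1}}\cdots s_{i_1}\ga}\ge2\eta\qquad(l=1,\ldots,D).$$
Also $s_{i_D}\cdots s_{i_1}\ga=\ga$. Fix an integer $n$ such that
$$n\eta\ge-\pr{2\rho_\fo,\ga}.\eqno(4)$$

Let $\delta>0$ be small. Start with a family whose last vector $\ga_k$ is sufficiently close to $\ga$, and extend it along
$n$ copies of $w$. By the argument above, each of the $nD$ steps is as close to a reflection as we wish. So we may assume that
$$|\ga_{k+lD}-\ga|\le\delta\quad(0\le l\le n),\qquad\pr{\a_{j_i},\ga_i}\le-\eta\quad(k<i\le k+nD).\eqno(5)$$

For a gallery of this family, let $x_l\in\Bun_\fo$ be the image of $y_{k+lD}$. The word $w^n$ is reduced, and consecutive
$y_i$ are distinct for large $X$. So $y_k,\ldots,y_{k+nD}$ is a minimal gallery in the building at $o$. In particular,
$x_l$ lies in the variety ${\rm Gr}^\nu(x_{l-1})$ of modifications of $x_{l-1}$ of type $\nu$. This variety is smooth of
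dimension $D$. Consider its Kodaira--Spencer map
$$\kappa_l:T_{x_l}{\rm Gr}^\nu(x_{l-1})\to H^1(\P^1,\ad x_l).$$
After dividing the family into classes, we may assume that one of the following two cases holds for all its galleries.

\medskip
{\em Case 1: the map $\kappa_l$ is injective for some fixed $l$.}
Work over $\Qb$. By Lemma \ref{l.two}, the torsor $x=x_{l-1}$ lies in one of finitely many isomorphism classes. By the same
lemma, ${\rm Gr}^\nu(x)$ is a finite union of locally closed subschemes, namely the preimages of the isomorphism classes.
The tangent space to such a subscheme is the kernel of the Kodaira--Spencer map. So this map is injective at only
finitely many points of ${\rm Gr}^\nu(x)$, and $x_l$ is one of them. The connected group $\Aut(x)$ fixes each of these points.

Let $\ff$ be the face of $\fa$ that contains the small positive multiples of $\nu$. The image of $y_{k+(l-1)D}$ in
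$\Bun_\ff$ is the pair that consists of $x$ and the initial direction of the segment from $x$ to $x_l$ in the building.
Hence these images fall into finitely many isomorphism classes, and the automorphism group of each of them is the
connected group $\Aut(x)$. The roots of $G_\ff$ are orthogonal to $\nu$, and so to $\ga$. Truncate the family at
$y_{k+(l-1)D}$, and apply Lemma \ref{l.count} with this $\ff$ and $q=0$. By (5), we get $s\le1+C\delta$, where $C$ is an
absolute constant.

\medskip
{\em Case 2: every $\kappa_l$ has rank at most $D-1$.}
All torsors $x_l$ agree outside $o$. Let $\mathcal L$ be the space of sections of their adjoint bundle over the punctured
formal disc at $o$, modulo the sections over $\P^1\setminus\{o\}$. Let $\p_l\subset\mathcal L$ be the image of the sections of
$\ad x_l$ over the formal disc. Then $H^1(\ad x_l)=\mathcal L/\p_l$. The variety ${\rm Gr}^\nu(x_{l-1})$ is an orbit of the
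parahoric group of $x_{l-1}$, so the image of $\kappa_l$ is $(\p_{l-1}+\p_l)/\p_l$. It follows that
$$\dim\,(\p_0+\p_n)/\p_n\le\sum_{l=1}^n\dim\,(\p_{l-1}+\p_l)/\p_l\le n(D-1).$$

Take $\ff=\fo$, and let $T'\subset T_\pi$ be the subspace tangent to the galleries with the same $y_0,\ldots,y_k$.
It has dimension $nD$. The Iwahori group of $y_k$ acts transitively on the minimal galleries of type $w^n$ that start
at $y_k$, and it lies in the parahoric group of $x_0$. Hence $\kappa(T')\subset(\p_0+\p_n)/\p_n$, and
$$\dim(T'\cap\ker\kappa)\ge nD-n(D-1)=n.$$
The subspace $T'$ is a term of the filtration of $T_\pi$. By (5), each of its line bundle quotients has degree at most
$(-\eta+o(1))\log X$. The other quotients of $T_\pi$ have degree at most $o(\log X)$. So by (1), Lemma \ref{l.count} applies
with $q=n\eta$; its assumption on $\Bun_\fo$ holds by Lemma \ref{l.two}. By (4) and (5),
$$s\le1-n\eta-\pr{2\rho_\fo,\ga}+C\delta\le1+C\delta,$$
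where $C$ is again an absolute constant.

\medskip
Since $\delta$ is arbitrarily small, both cases contradict $s>1$. This proves (2), and with it Theorem \ref{t.main}.

\end{document}
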